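\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Div}{div}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title{On triangulations of manifolds in which all vertex links are isomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in every odd dimension $d$, there is a single triangulated $(d-1)$-sphere $L$ such that every closed smooth $d$-manifold, orientable or not, has a simplicial triangulation with all vertex links isomorphic to $L$. No such sphere exists in any even dimension. Cooper and Thurston proved that five links suffice for closed orientable $3$-manifolds, and in higher dimensions it was known that some finite set of links suffices.

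The proof combines bordism theory with a construction of vertex-transitive spheres containing any prescribed ball without interior vertices.
\end{abstract}

\section{Introduction}

How much does the local structure of a triangulation reveal about the underlying manifold? For surfaces, it reveals a good deal. If all vertices of a triangulated closed surface have degree $k$, then the Euler characteristic has the sign of $6-k$, so one vertex link decides whether the surface is spherical, flat or hyperbolic. The following quantity measures how much local variety is needed in higher dimensions.

\begin{definition}
For $d\geq 1$, let $t(d)$ be the least size of a set $\mathcal{L}$ of triangulated $(d-1)$-spheres such that every closed smooth $d$-manifold has a triangulation in which each vertex link is isomorphic to a member of $\mathcal{L}$.
\end{definition}

Here and throughout, triangulations are simplicial complexes, and are compatible with the PL structure determined by the smooth structure.

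Cooper and Thurston \cite{CT} proved that five explicit links suffice to triangulate all closed orientable $3$-manifolds. They recorded that a finite set of links exists in every dimension, and that no particular such set was known for $d>3$. In a similar spirit, Brady, McCammond and Meier \cite{BMM} showed that edge degrees $4$, $5$ and $6$ suffice for closed orientable $3$-manifolds. In general dimension, Gaifullin \cite{G04,G08} studied which multisets of spheres occur as the vertex links of \emph{some} manifold, and related this problem to bordism and to local formulae for Pontryagin classes.

We determine $t(d)$ for all odd $d$.

\begin{theorem}\label{thm:main}
Let $d$ be odd. There is a triangulated $(d-1)$-sphere $L$ such that every closed smooth $d$-manifold has a triangulation in which the link of every vertex is isomorphic to $L$.
\end{theorem}

Dually, every closed smooth $d$-manifold can be decomposed, in general position, into copies of one combinatorial cell. The case $d=1$ is trivial. Our main concern is with $d\geq5$, where a manifold need not bound, and where the links of edges need not be isomorphic to their mirror images. The case $d=3$ costs only one additional construction, so we include it.

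The situation in even dimensions is quite different, as follows quickly from known local formulae. Write $p(k)$ for the number of partitions of $k$.

\begin{proposition}\label{prop:even}
If $d$ is even, then $t(d)\geq 2$. Moreover, $t(4k)\geq p(k)$ for all $k\geq1$.
\end{proposition}

\begin{corollary}
We have $t(d)=1$ if and only if $d$ is odd.
\end{corollary}

Theorem \ref{thm:main} is deduced from two results. The first supplies the link $L$.

\begin{theorem}\label{thm:transitive}
Let $d\geq3$ be odd, and let $B_1,\ldots,B_k$ be triangulated $d$-balls without interior vertices. Then there is a vertex-transitive triangulated $d$-sphere which contains each $B_i$ as an induced subcomplex.
\end{theorem}

The second says that the vertices of a suitable triangulation of any manifold can be gathered into balls, each of which has the vertex links of an entire sphere from a fixed list.

\begin{definition}\label{def:modelled}
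A \emph{model} is a pair $(Z,C)$, where $Z$ is a triangulated $d$-sphere and $C\subset Z$ is a $d$-ball whose boundary contains every vertex of $Z$. A ball $C'$ in a triangulated $d$-manifold $T$ is \emph{modelled on} $(Z,C)$ if there is an isomorphism $\phi:C'\to C$ such that, for each vertex $u$ of $C'$, the restriction of $\phi$ to $\lk_{C'}(u)$ extends to an isomorphism $\lk_T(u)\to\lk_Z(\phi(u))$.
\end{definition}

\begin{theorem}\label{thm:models}
Let $d\geq3$ be odd. There is a finite list of models such that every closed smooth $d$-manifold has a triangulation whose vertices are covered by pairwise disjoint balls, each modelled on a member of the list.
\end{theorem}

To obtain Theorem \ref{thm:main}, we embed the complement $B$ of $C$ in $Z$, for every model on the list, in one vertex-transitive sphere $X$. We then replace each ball modelled on $(Z,C)$ by the complement of $B$ in $X$.

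Section \ref{sec:tools} collects our conventions and the results we quote. Theorem \ref{thm:transitive} is proved in Section \ref{sec:transitive}. In Section \ref{sec:packets} we use bordism theory to prove a numerical version of Theorem \ref{thm:models}, in which only the multisets of links have to agree. Section \ref{sec:main} upgrades this to Theorem \ref{thm:models} and completes the proofs. Some open problems appear in Section \ref{sec:conc}.

\section{Definitions, background and tools}\label{sec:tools}

\subsubsection*{Notation and terminology}

From now on $d\geq3$ is a fixed odd integer, except in the proof of Proposition \ref{prop:even}. A number is \emph{bounded} if it has an upper bound depending only on $d$. Any other object is \emph{bounded} if it belongs to a finite set depending only on $d$. We may assume that the manifold $M$ to be triangulated is connected.

Spheres and balls are finite simplicial complexes which are PL spheres and PL balls. In a $k$-manifold, \emph{facets} and \emph{ridges} are the faces of dimensions $k$ and $k-1$. We write $\lk$ for the link, $*$ for the join, and $\sd$ for the barycentric subdivision. If $B\subset K$ is a ball of full dimension, $K-B$ is the union of the facets of $K$ outside $B$. A subcomplex is \emph{induced} if it contains every face whose vertices it contains. An oriented sphere is \emph{achiral} if it has an orientation-reversing automorphism.

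\subsubsection*{Tools from PL topology}

We use standard facts from \cite{RS} freely. In particular, if $B$ is a $d$-ball in a $d$-sphere $Z$, then $Z-B$ is a ball, and replacing a ball by another with the same boundary does not change the PL type of a manifold. We also use Pachner's theorem \cite{Pachner} that PL homeomorphic closed manifolds are related by bistellar moves, each of which is such a replacement.

\begin{fact}[Whitney's construction; see {\cite[Chapter IV]{Whitney}} and \cite{BKW}]\label{fact:whitney}
Every closed smooth $d$-manifold has a triangulation with bounded vertex degrees.
\end{fact}

\begin{fact}[Cohen \cite{Cohen}]\label{fact:cohen}
If a PL surjection between closed PL manifolds has collapsible point-inverses, then the manifolds are PL homeomorphic.
\end{fact}

To \emph{stack} on a $k$-ball $C$ in a $k$-manifold is to add a facet spanned by a ridge of $\partial C$ and a vertex outside $C$. A \emph{stacked ball} is obtained from one facet by repeated stacking. If $k\geq2$, all its vertices lie on its boundary.

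\begin{lemma}\label{lem:grow}
Let $C$ be a $k$-ball in a closed $k$-manifold $K$, and let $w$ be a vertex outside $C$. Suppose that either
\begin{itemize}
\item[(a)] $K$ is a sphere and $k\geq1$, or
\item[(b)] $k\geq2$ and $w$ is adjacent to a vertex $v\in\partial C$.
\end{itemize}
Then, by stellar subdivisions of ridges outside the current ball, and by stacking, we can add to $C$ precisely the vertex $w$ and all the subdivision vertices. In case (b), we need only subdivide ridges containing $v$ and stack facets containing $v$. (When $k=1$, subdividing a ridge means replacing a vertex other than $w$ by a new vertex.)
\end{lemma}

\begin{proof}
Case (a) is clear for $k=1$. Case (b) follows from case (a) in dimension $k-1$, applied to $\lk_C(v)\subset\lk_K(v)$, since subdividing $v*F$ subdivides $F$ in the link of $v$.

It remains to deduce (a) from (b) when $k\geq2$. Take a shortest sequence of facets $\tau_0,\ldots,\tau_r$, consecutive ones sharing a ridge, with $\tau_0\in C$ and $w\in\tau_r$. For $1\leq i<r$, subdivide $\tau_i\cap\tau_{i+1}$ by a new vertex $z_i$, and put $z_r=w$. Then $z_1\ldots z_r$ is a path. Stack $z_1$ on $\tau_0\cap\tau_1$, and apply (b) to $(z_i,z_{i+1})$ for $i=1,\ldots,r-1$. Each application leaves the remaining edges of the path intact.
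\end{proof}

\begin{lemma}\label{lem:replace}
Let $X$ be a $d$-sphere, let $\Gamma\leq\Aut(X)$, let $R\subset X$ be a $d$-ball, and let $R'$ be a $d$-ball with the same vertices and the same boundary as $R$. Call an edge of $R'$ \emph{new} if it is not in $R$. Suppose that
\begin{itemize}
\item[(i)] $R$ and $\gamma R$ share no facet, for each $\gamma\in\Gamma\setminus\{1\}$;
\item[(ii)] no new edge is an edge of $X$, and no $\gamma\in\Gamma\setminus\{1\}$ maps a new edge to a new edge;
\item[(iii)] every face of $R'$ which is not in $R$ contains a new edge.
\end{itemize}
Then replacing every $\gamma R$ by $\gamma R'$ produces a $\Gamma$-invariant $d$-sphere with the same vertices as $X$.
\end{lemma}

\begin{proof}
We must check that an interior face of $R'$ belongs neither to a surviving facet of $X$ nor to another translate of $R'$. If the face contains a new edge, this follows from (ii). Otherwise it is an interior face of $R$, so all facets of $X$ containing it lie in $R$. By (i) it is in no other $\gamma R$, and then by (ii) and (iii) it is in no other $\gamma R'$.
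\end{proof}

If $R$ has no interior vertices and $x$ is a vertex of $R$, let $R^x$ be the cone from $x$ over the faces of $\partial R$ not containing $x$. This is a ball with the same vertices and the same boundary as $R$.

\subsubsection*{Background from bordism theory}

A function on isomorphism classes of oriented spheres is \emph{odd} if reversing the orientation changes its sign. Gaifullin showed that the rational-valued odd functions form a cochain complex whose cohomology is the polynomial ring in the Pontryagin classes. This cohomology vanishes in odd degrees, which gives part (a) of the following.

\begin{fact}[Gaifullin \cite{G04,G08}; for (b), see also Levitt and Rourke \cite{LR}]\label{fact:gaifullin}\leavevmode
\begin{itemize}
\item[(a)] Let $d$ be odd, and let $f$ be an odd function from oriented $(d-1)$-spheres to a rational vector space. Suppose that $\sum_{v}f(\lk_Z v)=0$ for every oriented $d$-sphere $Z$. Then there is an odd function $g$ on oriented $(d-2)$-spheres, with values in the same space, such that $f(\Lambda)=\sum_{y}g(\lk_\Lambda y)$ for all $\Lambda$.
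\item[(b)] Each Pontryagin number of closed oriented triangulated $4k$-manifolds $T$ has the form $\sum_v f(\lk_T v)$, for some rational-valued odd function $f$.
\end{itemize}
All these sums are over vertices.
\end{fact}

Let $\Omega_*$ and $\mathfrak{N}_*$ be the oriented and unoriented smooth bordism rings. The \emph{Dold manifold} $P(a,b)$ is the quotient of $S^a\times\mathbb{CP}^b$ by $(x,z)\mapsto(-x,\bar z)$. We only use $a$ odd and $b$ even. In this case $P(a,b)$ is orientable, and a reflection of $S^a$ induces an orientation-reversing involution on it. Let $W(a,b)$ be the mapping torus of this involution.

\begin{fact}[Dold \cite{Dold}, Wall \cite{Wall}]\label{fact:wall}
The ring $\mathfrak{N}_*$ is generated by even-dimensional real projective spaces and the $P(a,b)$.

Let $\mathfrak{W}\subset\mathfrak{N}_*$ consist of the classes of manifolds whose first Stiefel--Whitney class is induced by a map to $S^1$. Taking a regular fibre of this map defines an additive homomorphism $\mathfrak{W}\to\Omega_*$, whose image contains $\Omega_d$ for all odd $d$. The ring $\mathfrak{W}$ is generated by the $W(a,b)$ and classes of orientable manifolds.
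\end{fact}

\begin{lemma}\label{lem:flat}
For $d$ odd, the groups $\Omega_d$ and $\mathfrak{N}_d$ are generated by total spaces of smooth bundles with finite structure group over bases which bound. For $\Omega_d$, the bases bound oriented manifolds and the structure groups preserve an orientation of the fibre.
\end{lemma}

\begin{proof}
A product $N\times P(a,b)$ is such a bundle over $\mathbb{RP}^a$, with structure group of order at most two. This deals with $\mathfrak{N}_d$.

For $\Omega_d$, consider a product $N\times W_1\times\cdots\times W_r$, where $N$ is oriented and each $W_i$ is some $W(a,b)$. The sum of the $r$ projections to $S^1$ induces its first Stiefel--Whitney class. A regular fibre is empty if $r=0$, and is $N\times P(a,b)$ if $r=1$. If $r\geq2$, it is a bundle over the $(r-1)$-torus whose structure group consists of the products of an even number of the $r$ involutions.
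\end{proof}

\subsubsection*{A rounding tool}

A family of sets is \emph{laminar} if any two members are nested or disjoint. The incidence matrix of a union of two laminar families is totally unimodular (see \cite[Chapter 41]{Schrijver}), which yields the following.

\begin{fact}\label{fact:round}
Suppose we are given a real number for each element of a finite set, and two laminar families of subsets. Then each number can be rounded up or down so that its sum over every member of either family is also rounded up or down.
\end{fact}

\section{Proof of the embedding theorem}\label{sec:transitive}

A \emph{chord} of a path is a pair of non-consecutive vertices.

\begin{proposition}\label{prop:free}
For every $n\geq1$, there exist a $d$-sphere $X$, a vertex-transitive group $\Gamma\leq\Aut(X)$, a $(d-2)$-face $\rho$ and a path $P\subset\lk_X(\rho)$ with $n$ edges, with the following properties. No chord of $P$ is an edge of $X$. No $\gamma\in\Gamma\setminus\{1\}$ maps a chord of $P$ to a chord of $P$, or a facet of $\rho*P$ to a facet of $\rho*P$.
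\end{proposition}

\subsubsection*{The $d\geq5$ case.}

Write $d=2m-1$, so that $m\geq3$. Let $q\equiv1\pmod m$ be large. Asymptotic notation refers to $q\to\infty$ with $m$ and $n$ fixed. Put
\[N=1+q+\cdots+q^{m-1},\qquad h=N-q^{m-1}=(N-1)/q.\]
Then $m$ divides $N$, and $q^m\equiv1\pmod N$.

Let $X_0=C_0*\cdots*C_{m-1}$, where each $C_i$ is the standard cycle on a copy of $\ZZ_N$. We index facets by $x\in\ZZ_N^m$, the facet $x$ using the edge $\{x_i,x_i+1\}$ of $C_i$. Let $\Gamma$ be generated by the automorphisms
\[\tau(x)=x+(1,q,\ldots,q^{m-1}),\qquad \zeta(x)=(x_{m-1}+N/m,\,x_0,\ldots,x_{m-2}).\]
We have $\zeta\tau\zeta^{-1}=\tau^{q^{m-1}}$ and $\zeta^m=\tau^{N/m}$. Hence $\Gamma$ has order $mN$ and acts regularly on the vertices.

Define two vectors in $\ZZ^{m-1}$ by
\[\mathbf t=(q,\ldots,q^{m-2},-h),\qquad \mathbf u=(q^2,\ldots,q^{m-2},-h,1).\]
(For $m=3$ these are $(q,-h)$ and $(-h,1)$.) Then $\tau^{iq+l}$ is translation by $(iq+l,\ i\mathbf u+l\mathbf t)$. Let $f(\alpha)=\alpha(\alpha-1)/2$, and consider the parabolic arc
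\[c(\alpha)=-\alpha\mathbf u-f(\alpha)\mathbf t\qquad(2\leq\alpha\leq n+1).\]
Its derivative is $-\mathbf u-(\alpha-\frac12)\mathbf t$, and $h=(1+o(1))q^{m-2}$, so every coordinate of $c$ is monotone. We can therefore choose a lattice path in $\ZZ^{m-1}$, monotone in each coordinate, whose points $p$ satisfy $p=c(\alpha(p))+O(1)$ for a non-decreasing parameter $\alpha(p)$. We may also require that it passes through $c(j)$, with parameter $j$, for each integer $2\leq j\leq n+1$.

Let $\rho_p$ be the facet of $C_1*\cdots*C_{m-1}$ indexed by $p$, and set
\[\lambda(p)=q+\lfloor\alpha(p)+\tfrac12\rfloor,\qquad R=\bigcup_p\ \bigcup_{0\leq k<\lambda(p)}\{k,k+1\}*\rho_p,\]
where $\{k,k+1\}$ is an edge of $C_0$. The lattice path is monotone and has diameter $O(h)=o(N)$, so the $\rho_p$ form a stacked ball, in either order. List the facets of $R$ with $p$ running backwards, and with $k$ increasing for each $p$. As $\lambda$ is non-decreasing, each facet after the first meets its predecessors in a union of one or two ridges. So $R$ is a ball. It has no interior vertices, since it covers none of the cycles $C_i$.

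\begin{claim}
If $\gamma\in\Gamma\setminus\{1\}$, then $R$ and $\gamma R$ share no facet.
\end{claim}

\begin{proof}
The sum of the coordinates modulo $N$ is preserved by $\tau$, is increased by $N/m$ by $\zeta$, and is $o(N)$ on $R$. So we need only consider powers of $\tau$.

Suppose that $\tau^s$ maps the facet $(k,p)$ of $R$ to the facet $(k',p')$ of $R$. By symmetry we may assume that $0<s=k'-k<\lambda(p')$. Write $s=iq+l$, with $i\in\{0,1\}$ and $|l|\leq q/2$. Then $p'-p\equiv i\mathbf u+l\mathbf t\pmod N$. The left side is $O(h)$. The last coordinate of the right side is $i-lh$, which has absolute value at most $N/2+1$. It follows that $l=O(1)$, and then that the congruence is an equality.

The last two coordinates of $\mathbf t/h$ and $\mathbf u/h$ tend to the independent vectors $(1,-1)$ and $(-1,0)$. Writing $\alpha=\alpha(p)$ and $\alpha'=\alpha(p')$, we deduce that
\[\alpha-\alpha'=i+o(1),\qquad f(\alpha)-f(\alpha')=l+o(1).\]
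If $i=0$, then $l=0$ and $s=0$. If $i=1$, then $l=\alpha'+o(1)$, and so $s=q+l=\lambda(p')$. Both are contradictions.
\end{proof}

Apply Lemma \ref{lem:replace} with $R'=R^0$, where $0\in C_0$. The new edges have the form $\{0,k\}\subset C_0$ with $2\leq k\leq q+n+1$, so (ii) holds. A face of $R^0$ through $0$ with no new edge lies in some $\{0,1\}*\rho_p$, so (iii) holds. Let $X$ be the resulting sphere. Its edges between vertices of $C_0$ have cyclic length at most $q+n+1$.

For $2\leq j\leq n+1$, the ridge $\{q+j\}*\rho_{c(j)}$ lies in $\partial R$, so $\{0,q+j\}*\rho_{c(j)}$ is a facet of $R^0$. Put $s_j=jq+f(j)$. Since $s_{j+1}-s_j=q+j$, the image of this facet under $\tau^{s_j}$ is $\{s_j,s_{j+1}\}*\rho_0$.

Take $\rho=\rho_0$ and $P=s_2s_3\ldots s_{n+2}$. The facets of $\rho*P$ are translates of distinct facets of $R^0$, so they have the required property. The chords have lengths
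\[s_{j+r}-s_j=rq+r(2j+r-1)/2\qquad(r\geq2).\]
For large $q$, these are distinct and lie strictly between $q+n+1$ and $N/2$. This proves Proposition \ref{prop:free} for $d\geq5$.

\subsubsection*{The $d=3$ case.}

Here we start from the universal cover of a layered triangulation of a lens space. Such complexes are well known (see \cite{JR,Smilansky,Gueritaud}); we check the properties we need.

Let $F_2=1,F_3=2,F_4=3,\ldots$ be the Fibonacci numbers, and let $\ell=2n+5$ and $N=F_\ell$. Let $V_j$ be the complex on $\ZZ_N$ formed by all translates of
\[\Delta_i=\{0,F_i,F_{i+1},F_{i+2}\}\qquad(2\leq i\leq j).\]
For $j\leq\ell-4$, this is a solid torus bounded by the translates of $\{0,F_j,F_{j+2}\}$ and $\{0,F_{j+1},F_{j+2}\}$. Indeed, $V_2$ is a cyclic chain of tetrahedra. Each later tetrahedron is attached along two adjacent boundary triangles, and introduces an edge of a new length $F_{j+2}<N/2$.

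Put $a=F_{\ell-2}$, a unit modulo $N$. Then $\Delta_{\ell-3}=\{-2a,-a,0,a\}$, so its translates form the solid torus $aV_2$. This meets $V_{\ell-4}$ exactly in their common boundary. The boundary of the triangle $\{0,a,2a\}$ winds once round $V_{\ell-4}$, because $a+a+F_{\ell-3}=N$. So $X_0=V_{\ell-3}$ is a simply connected union of two solid tori, and hence a $3$-sphere. Let $\Gamma=\ZZ_N$.

If $i\geq2$ and $k\geq i+3$, then $F_{k-1}<F_k-F_i<F_k$. These differences are therefore distinct, and none is a Fibonacci number. Consequently Lemma \ref{lem:replace} applies to the stacked ball $R=\Delta_2\cup\cdots\cup\Delta_{\ell-4}$ and to $R'=R^{1}$, whose new edges are the $\{F_2,F_k\}$ with $5\leq k\leq\ell-2$. The ball $R^1$ contains $\rho*P$, where $\rho=\{0,1\}$ and $P=F_3F_5\ldots F_{2n+3}$. The same inequalities show that the chords of $P$ behave as required. This completes the proof of Proposition \ref{prop:free}.

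\subsubsection*{Inserting a prescribed ball.}

\begin{proof}[Proof of Theorem \ref{thm:transitive}.]
By gluing the $B_i$ together along boundary ridges, we reduce to the case of one ball $B$. We consider pairs $(S,\rho)$ such that $S$ is a $d$-sphere containing $B$ as an induced subcomplex, and $\rho$ is a face disjoint from $B$ whose link contains every vertex outside $\rho$. Coning off $\partial B$ gives such a pair, with $\rho$ a single vertex.

Let $E$ be a full-dimensional ball in $\lk_S(\rho)$ without interior vertices. We may replace $\rho*E$ by the cone over its boundary from a new vertex $z$. This preserves the above properties, and replaces $E$ by $z*\partial E$ in the link of $\rho$.

If the link has dimension at least two, such moves realise stellar subdivisions of its ridges. By Lemma \ref{lem:grow}, we may thus arrange that the link contains a stacked ball $E$ through all its vertices. Apply the move to this $E$, and replace $\rho$ by $\rho*z$, whose link is $\partial E$. Repeating this, we reach a pair in which $\lk_S(\rho)$ is a cycle. Finally, apply the move to each edge of the cycle, so that no two vertices of $B$ are consecutive.

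Delete an edge from the cycle to obtain a path $P$, and identify $R=\rho*P$ with the ball provided by Proposition \ref{prop:free}. The ball $R'=S-R$ has the same vertices and boundary as $R$, and each of its faces outside $R$ contains a chord of $P$. By Lemma \ref{lem:replace}, there is a vertex-transitive sphere containing $R'$, and hence $B$.

Any two vertices of $B$ form a chord of $P$, so a face of this sphere containing both lies in $R'$. As $B$ is induced in $R'$, it is induced in the sphere.
\end{proof}

\section{Partitioning the vertex links into those of spheres}\label{sec:packets}

A \emph{local orientation} at a vertex is an orientation of its star. A \emph{colouring} of a $d$-dimensional complex is a proper colouring of its vertices by $0,\ldots,d$.

\begin{definition}
A \emph{packet} in a triangulated $d$-manifold $T$ is a set $U$ of vertices with local orientations, together with an oriented $d$-sphere $Z$, a bijection $\phi$ from $U$ to the vertex set of $Z$, and orientation-preserving isomorphisms $\psi_v:\lk_T(v)\to\lk_Z(\phi(v))$ for $v\in U$.

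The packet has \emph{width} at most $b$ if any two of its vertices are joined in $T$ by a walk of length at most $b$ which carries one local orientation to the other. It is \emph{coloured} if $T$ and $Z$ are coloured and all the maps preserve colours.
\end{definition}

This section is devoted to the following.

\begin{proposition}\label{prop:packets}
Every closed smooth $d$-manifold has a coloured triangulation of bounded degree whose vertex set is partitioned into coloured packets of bounded width.
\end{proposition}

\subsubsection*{A group of links.}

Let $\mathcal F$ be the free abelian group on isomorphism classes of oriented $(d-1)$-spheres, and let $\iota$ be the involution of $\mathcal F$ which reverses orientations. For a closed oriented triangulated $d$-manifold $K$, let $[K]\in\mathcal F$ be the sum of its vertex links.

Let $O$ be the boundary of the $d$-dimensional cross-polytope, and call a facet \emph{plain} if all its vertices have link $O$. For an oriented connected sum along plain facets, we have
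\[[K\#K']=[K]+[K']-\sigma,\qquad\text{where }\sigma=(d+1)(2\,O-O\#O).\]
Call a sphere \emph{pointed} if it has two disjoint plain facets. Taking the connected sum of any manifold with the boundary of a cross-polytope creates a plain facet. So we may fix a ball, the \emph{plug}, whose boundary is that of a $d$-simplex and which has two disjoint plain facets with all their vertices interior.

Let $\mathcal U$ be the set of vectors $[Z]-\sigma$, where $Z$ is a pointed oriented $d$-sphere. These vectors are non-negative, and connected sum shows that $\mathcal U$ is closed under addition. Every $\Lambda$ occurs with a positive coefficient in some member of $\mathcal U$: take the suspension of $\Lambda$, and insert a plug away from the relevant apex. Put
\[H=\mathcal U-\mathcal U,\qquad Q=\mathcal F/H,\]
and let $\pi:\mathcal F\to Q$ be the projection. The involution $\iota$ acts on $Q$.

\begin{lemma}\label{lem:local}\leavevmode
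\begin{itemize}
\item[(a)] If an oriented $d$-sphere $Z$ has two disjoint facets, then $\pi[Z]=\pi(\sigma)$.
\item[(b)] Suppose that $K'$ is obtained from $K$ by retriangulating the interior of a ball $B$, and that the stars of all vertices of $B$ lie in some ball $B^+\subset K$. Then the change in the sum of the vertex links, oriented by an orientation of $B^+$, lies in $H$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Insert a plug in the first facet, in the second, or in both. This gives pointed spheres $Z_1,Z_2,Z_{12}$ with $[Z]=[Z_1]+[Z_2]-[Z_{12}]$.

(b) Cone off $\partial B^+$ and insert a plug in a facet of the cone. Performing the retriangulation in this sphere causes the same change. Both the old and the new sphere are pointed.
\end{proof}

Let $M$ be a closed oriented PL $d$-manifold, with triangulation $T$, and put $\pi(M)=\pi[\sd^2T]$. This does not depend on $T$. Indeed, if a bistellar move takes place in a ball $B$, then the simplicial neighbourhood of $\sd^2B$ in $\sd^2T$ is a regular neighbourhood of $B$, and so is a ball. We may then apply Lemma \ref{lem:local}(b). If $M$ is not oriented, we define $\pi(M)\in Q/(1-\iota)Q$ in the same way, using arbitrary local orientations.

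\begin{lemma}\label{lem:vanish}
We have $\sigma\in H$. Moreover, $\pi(M)=0$ for every closed smooth $d$-manifold $M$, in both the oriented and the unoriented sense.
\end{lemma}

\begin{proof}
We give the oriented argument; for the other, ignore orientations. The first steps follow the theory of cutting and pasting invariants \cite{KKNO}.

Suppose that $A,A'$ are to be glued to $B,B'$ along a common boundary. Choose triangulations in which $A$ and $A'$ have identical collars, and likewise $B$ and $B'$. Counting links then gives
\[\pi(A\cup B)+\pi(A'\cup B')=\pi(A\cup B')+\pi(A'\cup B).\]
Write $s=\pi(\sigma)=\pi(S^d)$ and $a_k=\pi(S^k\times S^{d-k})$. If $M'$ is obtained from $M$ by surgery on a $k$-sphere, it follows that
\begin{equation}\label{eq:surgery}
\pi(M)+s=\pi(M')+a_k.
\end{equation}
Taking $M=S^d$ gives $a_k+a_{k+1}=2s$ for $0\leq k<d$.

Now let $d=2j+1$. Take two copies of the cell complex $\partial\Delta^{j+1}\times\Delta^{j+1}$, each with a product collar attached. Gluing them by the identity gives $S^j\times S^{j+1}$, while gluing them by the interchange of the two boundary factors gives $S^d$. The interchange is an automorphism of the collar, and each half has an orientation-reversing automorphism. So corresponding barycentric subdivisions of the two complexes have the same oriented links, and $a_j=s$. Hence $a_k=s$ for all $k$. But $a_0=2s$, so $s=0$.

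By (\ref{eq:surgery}), $\pi$ is now invariant under surgery and vanishes on spheres, so it defines a homomorphism $\Omega_d\to Q$. Consider one of the bundles in Lemma \ref{lem:flat}. Triangulate its base, and triangulate its fibre equivariantly, as is possible for any smooth action of a finite group \cite{Illman}. The products of simplices give a cell structure on the total space. Over the star of each base simplex, this is isomorphic to that of the trivial bundle, preserving orientation. So $\pi$ takes the same value on the total space as on the product of base and fibre, which bounds. Hence $\pi$ vanishes on $\Omega_d$.
\end{proof}

The next lemma says that, rationally, this vanishing has a local explanation.

\begin{lemma}\label{lem:rational}
Let $V=Q\otimes\QQ$.
\begin{itemize}
\item[(a)] If the $(d-1)$-sphere $\Lambda$ is a join of barycentric subdivisions of spheres, then $\pi(\Lambda+\iota\Lambda)=0$ in $V$.
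\item[(b)] Let $T$ be a triangulated closed $d$-manifold. If a vertex of $\sd^2T$ is not a vertex of $T$, then its link has class $0$ in $V$.
\item[(c)] There is an odd function $g$ on oriented $(d-2)$-spheres, with values in the $(-1)$-eigenspace of $\iota$ on $V$, such that $\pi(\sd^2\Lambda)=\sum_y g(\lk_\Lambda y)$ in $V$ for all oriented $(d-1)$-spheres $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $\Lambda$ as the join of $j$ copies of $S^0$ and a sphere $Y$, where $Y$ is empty or is a join of barycentric subdivisions. We use induction on the dimension of $Y$. The suspension of $\Lambda$ has two disjoint facets, so its class is zero. Its links sum to
\[(j+1)(\Lambda+\iota\Lambda)+\sum_{y\in Y}(S^0)^{*(j+1)}*\lk_Y(y).\]
Each term of the last sum is achiral, and so vanishes in $V$ by induction.

(b) Such a link is a join of barycentric subdivisions. It is also achiral, because the boundary of a simplex of positive dimension admits a reflection.

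(c) By (a), the function $\Lambda\mapsto\pi(\sd^2\Lambda)$ is odd, and takes values in the $(-1)$-eigenspace. By (b), its sum over the links of any $d$-sphere $Z$ is $\pi[\sd^2Z]=0$. Now apply Fact \ref{fact:gaifullin}(a).
\end{proof}

\subsubsection*{Redistributing the links.}

Let $T_0$ be a triangulation of $M$ of bounded degree, and put $T=\sd^2T_0$. Choose a rooted spanning tree $\Theta$ of the graph of $T_0$, and local orientations which agree along $\Theta$. For an edge $vu$ of $T_0$, let $\iota_{vu}$ be the identity if the local orientations agree along $vu$. Otherwise, let $\iota_{vu}=\iota$ and call the edge \emph{twisted}. A \emph{flow} is a function $h$ on directed edges, with values in $\mathcal F$, $Q$ or $V$, such that $h_{uv}=-\iota_{vu}h_{vu}$. We write $\Div h(v)=\sum_uh_{vu}$.

Every vertex of $T_0$ lies in at least $d+1$ facets. By Hall's theorem, we can therefore choose distinct facets $\Delta_v\ni v$. Assign each vertex of $T$ to a vertex of the smallest face of $T_0$ containing it, assigning those interior to $\Delta_v$ to $v$. Let $y_v\in\mathcal F$ be the sum of the links of the vertices assigned to $v$, oriented by the local orientation at $v$. This is a bounded vector.

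\begin{lemma}\label{lem:flow}
There is a $Q$-valued flow $h$, with bounded values, such that $\Div h(v)=\pi(y_v)$ for all $v$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:rational}, applying $g$ to the oriented links of the edges of $T_0$ gives a $V$-valued flow with bounded values and the required divergence in $V$. We call this flow $g$ as well. Choose a finitely generated $\iota$-invariant subgroup $A\leq Q$, depending only on $d$, such that all possible $\pi(y_v)$ lie in $A$ and all possible $g_{vu}$ lie in $A\otimes\QQ$. Only finitely many elements of $A$ have image of a given bounded norm in $A\otimes\RR$.

Direct the edges outside $\Theta$ arbitrarily, and let $\Theta_v$ be the set of descendants of $v$, including $v$. The sets of these edges with tail in $\Theta_v$ form one laminar family, and the sets with head in $\Theta_v$ form another. Apply Fact \ref{fact:round} in each coordinate of a basis of $A$ modulo torsion, separately for twisted and untwisted edges. We obtain values $h_e\in A$ on the edges outside $\Theta$, such that the errors $h_e-g_e$, and their sums over all the sets just described, have bounded norm.

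For a vertex $v$ with parent $v^+$, define
\begin{equation}\label{eq:tree}
h_{vv^+}=\sum_{w\in\Theta_v}\Bigl(\pi(y_w)-\sum_{u:\,wu\notin\Theta}h_{wu}\Bigr).
\end{equation}
The flow $g$ satisfies the same formula in $V$, so these values are bounded. The divergence is now correct except at the root. There the shortfall is a bounded element, equal to
\[b=\sum_v\pi(y_v)-\sum_{e\text{ twisted}}(1-\iota)h_e.\]
If $M$ is orientable, there are no twisted edges, and $b=0$ by Lemma \ref{lem:vanish}. Otherwise, the same lemma gives $b=(1-\iota)c$ for some $c\in Q$, which we may choose as a function of $b$. Add $c$ to the value on one twisted edge and recompute (\ref{eq:tree}). All values remain bounded, and the shortfall disappears.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:packets}.]
Lift $h$ to an $\mathcal F$-valued flow $\tilde h$ with bounded values. For each $v$, insert a plug in a facet of $T$ whose vertices are all interior to $\Delta_v$, and assign the new vertices to $v$. By Lemma \ref{lem:local}(b), this changes $y_v$ to a bounded vector $y'_v\in y_v+H$. Thus
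\[x_v=y'_v-\Div\tilde h(v)\]
lies in a finite set $\mathcal X\subset H$ depending only on $d$.

Since $\sigma\in H$, for each $x\in\mathcal X$ there is $u_x\in\mathcal U$ with $x+u_x\in\sigma+\mathcal U$. Let $u^*$ be the sum of all the $u_x$ and of some further members of $\mathcal U$. Then $x+u^*$ is the sum of the links of a sphere, for every $x\in\mathcal X$. We choose the further members so that $u^*$ has very large coefficients on the finitely many links which can occur in a value of $\tilde h$. The vector $u^*$ depends only on $d$.

Let $Z^*$ be a pointed sphere with $[Z^*]=\sigma+u^*$. At a plain facet of each plug, take the connected sum with a copy of $Z^*$, respecting the local orientation, and assign the new vertices to the corresponding $v$. We obtain a triangulation $T_1$ of $M$, of bounded degree, in which the links assigned to $v$ sum to $y'_v+u^*$.

Now reassign vertices according to $\tilde h$. If $\Lambda$ has coefficient $r>0$ in $\tilde h_{vu}$, then $v$ passes to $u$ exactly $r$ of its original vertices with link $\Lambda$, and these take their local orientations from $u$ along the edge $uv$. There are enough such vertices by the choice of $u^*$. Afterwards, the links assigned to $v$ sum to $x_v+u^*$. So we have a partition of $T_1$ into packets of bounded width.

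To obtain colours, we pass to $\sd T_1$ and the spheres $\sd Z$, colouring barycentres by dimension. The \emph{type} of a face of dimension $j\geq1$ consists of $j$ and the unoriented isomorphism class of its link. The type determines the coloured link of the barycentre, and this link has a colour-preserving reflection. So it suffices to distribute these faces among the packets, giving each packet as many faces of each type as its sphere has.

Give weight $1/(j+1)$ to each incidence between a $j$-face and one of its vertices. Each face has total weight $1$. The total weight of a given type at the vertices of a packet is determined by their links, so it equals the number of faces of that type in the packet's sphere. By Fact \ref{fact:round}, we can round the weights to $0$ or $1$ while preserving all these totals. This assigns each face to the packet of one of its vertices, from which it takes its local orientation. Degrees and widths remain bounded.
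\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

The vertices of a packet are generally arranged quite differently in $T$ and in $Z$. We tie them together by rods which follow different routes in the two manifolds, but which have the same ends and the same combinatorial type. The aim resembles that of turning a dissection into a hinged dissection \cite{hinged}.

\begin{proof}[Proof of Theorem \ref{thm:models}.]
Let $T$ be given by Proposition \ref{prop:packets}. Its packets have bounded size, so their spheres are bounded. We write $\gamma(c)$ for the vertex of colour $c$ in a facet $\gamma$, and $D(v)$ for the block dual to a vertex $v$. Extend each $\psi_v$ to the star of $v$, so that it identifies $D(v)$ with $D(\phi(v))$.

\medskip\noindent\emph{Step 1: tunnels and rods.}
Let $k$ and $J$ be large bounded integers. A \emph{word} is a sequence of colours $c_0,\ldots,c_r$, with $1\leq r\leq k$, in which consecutive colours differ. A \emph{track} is a word together with an index in $\{1,\ldots,J\}$.

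In a standard coloured $d$-simplex, choose small, pairwise disjoint $(d-1)$-simplices called \emph{gates}. There is one for each track, each step $s\in\{1,\ldots,r\}$ and each \emph{lane} $0$ or $1$. It lies in the interior of the wall between the blocks of colours $c_{s-1}$ and $c_s$. Copy these gates into every facet of $T$ and of each $Z$.

Fix a track and a vertex $v$ of $T$ of colour $c_s$. If $0<s<r$, then $\partial D(v)$ carries equally many gates of steps $s$ and $s+1$, namely two of each for every facet at $v$. We choose a bijection between them, and join paired gates by a \emph{tunnel}, that is, a prism $\Delta^{d-1}\times[0,1]$ in $D(v)$ meeting $\partial D(v)$ only in its two ends. If $s=0$ or $s=r$, we instead attach to each gate of step $1$ or $r$, respectively, a \emph{blind} tunnel ending in the interior of $D(v)$. As $d\geq3$, all tunnels can be made disjoint. We transfer them to $Z$ using $\psi_v$.

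Whatever bijections are chosen, the tunnels of a track join up, both in $T$ and in each $Z$, to form \emph{rods} $\Delta^{d-1}\times[0,r+1]$. Each rod starts and ends with a blind tunnel, and passes through blocks of colours $c_0,\ldots,c_r$.

The \emph{pieces} are the rods, which receive the colour $d+1$, and the closures of the blocks with their tunnels removed, which keep their colours. Each piece is a connected $d$-manifold with boundary. We allot each rod to the packet of the block in which it starts.

There is then a bijection from the pieces of a packet to the pieces of its sphere $Z$, with an isomorphism $\theta_P$ from each piece $P$ to its image. For blocks this is given by $\psi_v$. A rod is sent to the rod of $Z$ with the corresponding first tunnel, by the product map which extends $\psi_v$ on that tunnel. In both cases, $\theta_P$ preserves the set of colours of the pieces containing each point.

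An end face of a rod $P$, lying against a block $P'$ of the same packet, is a \emph{tie} if $\theta_P$ and $\theta_{P'}$ agree on it. The initial face of each rod is a tie.

\medskip\noindent\emph{Step 2: connecting each packet by ties.}
Fix a packet $U$. An \emph{exit} at $v\in U$ is a facet $\gamma\ni v$ together with a colour $c$ other than that of $v$. Call it \emph{steady} if $w=\gamma(c)$ lies in $U$ and $\psi_w(\gamma)=\psi_v(\gamma)$. In that case, a rod with $r=1$ is tied to both $D(v)$ and $D(w)$.

Consider the components into which the steady exits divide $U$. If some component has only steady exits, then it is closed under adjacency in $T$, so it is all of $U$. Otherwise, every component has an unsteady exit. It therefore suffices to tie a rod to the blocks of two vertices $v,w\in U$ with unsteady exits $(\gamma,c)$ and $(\gamma',c')$.

Call a sequence of facets a \emph{gallery} if consecutive members share a ridge. Since the width is bounded, there is a gallery of bounded length from $\gamma$ to $\gamma'$ in $T$ which carries the local orientation at $v$ to that at $w$. There is also a gallery of bounded length from $\psi_v(\gamma)$ to $\psi_w(\gamma')$ in $Z$.

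Take a sufficiently long word, with $r\geq4$, in which $c_0$ and $c_r$ are the colours of $v$ and $w$, while $c_1=c$ and $c_{r-1}=c'$. Adjacent facets share the vertices of all colours but one. So, by repeating facets, we can turn each gallery into a sequence $\gamma_1,\ldots,\gamma_r$ with $\gamma_s(c_s)=\gamma_{s+1}(c_s)$ for $0<s<r$. On a track with this word, we ask for one rod in $T$ and one in $Z$ whose gates of step $s$ lie in the respective facets $\gamma_s$. The rod in $T$ is to use lane $0$ throughout. The rod in $Z$ is to use lane $0$ at steps $1$ and $r$, and lane $1$ at all other steps.

For each $0<s<r$, this prescribes two pairs in the bijections of Step 1, the second being pulled back from $Z$. They could conflict only by sharing a gate in the same block. By the choice of lanes, that gate would have step $1$ or step $r$. But this would mean precisely that $(\gamma,c)$ or $(\gamma',c')$ is steady. So both requests can be met.

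The two rods now correspond under $\theta$, and end in corresponding blind tunnels. On the final face, $\theta$ and $\psi_w$ differ by a permutation of the vertices. This permutation is even, since $\psi_v$ and $\psi_w$ preserve orientation and the route in $T$ carries one local orientation to the other. We remove it by twisting a tunnel which lies on the route in $Z$ but not on the route in $T$. Both ends of the rod are now ties.

Each packet needs boundedly many such rods, and each request involves only blocks within bounded distance of the packet. If $J$ is large enough, we can choose indices greedily so that requests involving a common block use different tracks. All requests can then be met simultaneously. Hence the pieces of each packet are connected by ties.

\medskip\noindent\emph{Step 3: a new triangulation.}
Triangulate each tunnel barycentrically. Fix a triangulation of the walls in the standard simplex which agrees with this on the gates, and extend over the rest of each block. There are boundedly many possibilities for a block with its bijections and twists, and we make one choice of tunnels and triangulation for each. Then subdivide everything barycentrically, so that the vertices of each simplex are ordered by dimension. The maps $\theta_P$ are now simplicial and order-preserving.

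Form the cell complex with cells $\tau\times\Delta^S$, where $\tau$ is a simplex, $S$ is a non-empty set of pieces containing $\tau$, and $\Delta^S$ is the simplex with vertex set $S$. This amounts to pulling the pieces apart and filling the gaps with products. Near a point in $j+1$ pieces, the decomposition into pieces is the product of $\RR^{d-j}$ with the normal fan of a $j$-simplex. The new complex replaces this fan by the decomposition of $\RR^j$ according to the nearest face of the simplex. So it is a PL manifold. Its projection to $M$ has simplices as point-inverses, so it is PL homeomorphic to $M$ by Fact \ref{fact:cohen}.

The members of $S$ have distinct colours, and so are ordered. Triangulate each cell by the chains in the product order. This gives a triangulation $T'$ of $M$, whose vertices are the pairs $(x,P)$ with $x$ a vertex of the piece $P$. The same construction turns each $Z$ into a bounded sphere $Z'$.

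For a packet $U$, let $U'$ be the set of vertices $(x,P)$ such that $P$ is allotted to $U$. The sets $U'$ partition the vertices of $T'$, and the maps $\theta_P$ give a bijection $\phi'$ from $U'$ to the vertex set of $Z'$. If we name the pieces containing $x$ by their colours, then the star of $(x,P)$ is determined by the star of $x$ in $P$ and the sets of colours on its simplices. Thus $\theta_P$ induces an isomorphism $\psi'_u$ from the star of $u=(x,P)$ to that of $\phi'(u)$.

Let $U_0\subset U'$ consist of those $(x,P)$ for which $x$ is interior to $P$ or to a tie of $P$. Let $Y$ be the union of their stars. Every facet of $Y$ lies in a single piece, or in the product of a tie with an interval. So all vertices of $Y$ lie in $U'$, and
\begin{equation}\label{eq:agree}
\text{$\phi'$ embeds $Y$ in $Z'$, and $\psi'_u$ agrees with $\phi'$ on every facet of $Y$ containing $u$.}
\end{equation}
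Since the pieces were barycentrically subdivided and are connected by ties, $U_0$ induces a connected graph, and every vertex of $U'\setminus U_0$ has a neighbour in $U_0$.

\medskip\noindent\emph{Step 4: the balls.}
Start with a facet at a vertex of $U_0$. Apply Lemma \ref{lem:grow}(b) repeatedly, always with $v\in U_0$, until the stacked ball contains all of $U'$. No edge is destroyed, since $d\geq3$.

All subdivisions take place at ridges interior to $Y$, so they do not affect links at vertices of other packets. We perform the same subdivisions in $Z'$. By (\ref{eq:agree}), the maps $\phi'$ and $\psi'_u$ extend over each subdivision, and (\ref{eq:agree}) continues to hold, also for the new vertices.

We obtain a stacked ball in $Y$ containing $U'$ and all the new vertices. By (\ref{eq:agree}), it is modelled on the subdivided sphere $Z'$ together with its own image under $\phi'$. Our choices can be made to depend only on the bounded pair $(Z',\phi'(U_0))$, so finitely many models occur. The balls of different packets are disjoint, and together they cover all the vertices.
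\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.]
Let $(Z_i,C_i)$ be the models in Theorem \ref{thm:models}. Each $B_i=Z_i-C_i$ is a ball without interior vertices. By Theorem \ref{thm:transitive}, there is a vertex-transitive sphere $X$ containing every $B_i$ as an induced subcomplex. Let $L$ be the vertex link of $X$.

Given $M$, take a triangulation $T$ as in Theorem \ref{thm:models}. Replace each ball $C'$ modelled on $(Z_i,C_i)$ by a fresh copy of the ball $X-B_i$, glued along $\partial C'\cong\partial C_i=\partial B_i$. Since $B_i$ is induced in $X$, every face of $X-B_i$ outside $\partial B_i$ has a fresh vertex. So the result is a simplicial complex, and it triangulates $M$.

A fresh vertex has the same link as in $X$. Any other vertex $u$ lies in exactly one of the balls $C'$. By Definition \ref{def:modelled}, its link in $T-C'$ is isomorphic to the link of $\phi(u)$ in $B_i$, by an isomorphism which agrees with $\phi$ on the boundary. Its new link is therefore isomorphic to
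\[\lk_{B_i}(\phi(u))\cup\lk_{X-B_i}(\phi(u))=\lk_X(\phi(u))\cong L.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:even}.]
If a triangulation has $n$ vertices, all with link $L$, then its Euler characteristic is
\[n\sum_{F\in L}\frac{(-1)^{|F|}}{|F|+1},\]
where the sum includes the empty face. For even $d$, the same $L$ therefore cannot serve for both the sphere and the torus.

By Fact \ref{fact:gaifullin}(b), each link type contributes a fixed vector, up to sign, to the vector of Pontryagin numbers of an oriented $4k$-manifold. The Pontryagin vectors of products of complex projective spaces span a space of dimension $p(k)$. So at least $p(k)$ types are needed.
\end{proof}

\section{Conclusion and related problems}\label{sec:conc}

We have shown that one vertex link suffices for all closed smooth $d$-manifolds exactly when $d$ is odd. In even dimensions we have only the lower bounds of Proposition \ref{prop:even}.

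\begin{question}
Is $t(d)=2$ whenever $d\equiv2\pmod4$? Is $t(4k)-p(k)$ bounded as $k\to\infty$?
\end{question}

Smoothness entered our proof only through Fact \ref{fact:whitney} and the last paragraph of the proof of Lemma \ref{lem:vanish}. All PL manifolds of dimension at most seven are smoothable, so in those odd dimensions Theorem \ref{thm:main} covers every closed PL manifold. In higher dimensions, we do not know whether $\pi$ vanishes on the whole PL bordism group.

\begin{question}
Does Theorem \ref{thm:main} hold for all closed PL manifolds of odd dimension $d\geq9$?
\end{question}

Our link $L$ is very large, and we have not tried to estimate its size. Nor does the construction produce flag complexes. A flag version would give one finite graph $G$ such that every closed smooth $d$-manifold is the clique complex of a graph in which all vertex neighbourhoods induce copies of $G$. It would be interesting to know whether such a graph exists for every odd $d$.

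\end{document}
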